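# Non-convex growth models rescaling to the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the growth equation $\partial_th=\partial_x^2h+\varepsilon F(\partial_xh)+\xi_\rho$ on the line, where the Gaussian noise is smooth in space. The function $F$ may be non-convex, as long as a Gaussian average of it is convex. We prove that the solution flow converges to the directed landscape as $\varepsilon\to0$, on every length scale $\ell\ge\varepsilon^{-20}$. No upper bound is placed on $\ell$, so time may be sent to infinity before the asymmetry is sent to zero. The proof uses no explicit invariant measure, no Hopf–Cole transform and no variational formula for the model.

## 1 Introduction

Consider the interface growth model
$$\partial_th=\partial_x^2h+\varepsilon F(\partial_xh)+\xi_\rho,\qquad x\in\mathbb R.\tag{1.1}$$
Here $\xi_\rho$ is the spatial convolution of space-time white noise $\xi$ with an even smooth function $\rho$ supported in $[-1,1]$. We normalise $\int\rho=2$.

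Hairer and Quastel [HQ18] showed that models of this type converge to the KPZ equation on lengths of order $\varepsilon^{-2}$ and times of order $\varepsilon^{-4}$. The limiting coupling constant is $\frac12\int F''d\mu_0$, where $\mu_0$ is the Gaussian law of the slope in the stationary linear equation. They note that such approximation results say little about later times.

At later times one expects the KPZ fixed point [MQR21] and the directed landscape [DOV22]. These are known to govern the KPZ equation [QS23, Vir20, Wu23]. Combining the two convergence statements, however, sends $\varepsilon\to0$ before $t\to\infty$, and gives no information on the long-time behaviour of any single equation (1.1). This article treats the opposite order of limits.

### 1.1 Main result

Write $\langle v\rangle=\sqrt{1+v^2}$ and $R=\rho*\rho$. For (1.1), the measure $\mu_0$ is centred with variance $C_0=R(0)/2$.

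**Assumption 1.1.** The function $F\in C^3$ is even and Lipschitz. There are $\nu>1$ and $c,C>0$ such that, for all $\theta\in\mathbb R$,
$$|F''(\theta)|+|F'''(\theta)|\le C\langle\theta\rangle^{-\nu},\qquad \lambda(\theta):=\tfrac12\int F''(\theta+v)\,\mu_0(dv)\ge c\langle\theta\rangle^{-\nu}.$$

Thus the Hairer–Quastel coupling constant is positive at every tilt. An example is $F(v)=\sqrt{1+v^2}+e^{-v^2}\cos\omega v$ with $\omega$ large, which has many wells and satisfies $F''(0)<0$.

Let $\mathcal C$ be the set of continuous functions of at most linear growth. Write $\Phi_{s,t}:\mathcal C\to\mathcal C$ for the solution maps of (1.1), and $\Phi_t=\Phi_{0,t}$. We will see that, for small $\varepsilon$, the growth speed
$$H(\theta)=\lim_{t\to\infty}t^{-1}\,\mathbb E\,\Phi_t(\theta x)(0)$$
exists, and that $\Lambda(\theta)=H(\theta)-H(0)$ is even, convex and positive for $\theta\ne0$. To a length $\ell$ we associate the time
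$$\tau=\tau_\varepsilon(\ell)=\frac{\ell^{1/2}}{4\Lambda(\ell^{-1/2})}$$
and the rescaled maps
$$\Phi^{\varepsilon,\ell}_{s,t}f(y)=\ell^{-1/2}\Big[\Phi_{s\tau,t\tau}\big(\ell^{1/2}f(\cdot/\ell)\big)(\ell y)-(t-s)\tau H(0)\Big].$$
With $\mathcal L$ the directed landscape, set $\Phi^{\mathcal L}_{s,t}f(y)=\sup_x\{f(x)+\mathcal L(x,s;y,t)\}$.

**Theorem 1.2.** *Let $F$ satisfy Assumption 1.1, let $\varepsilon_n\to0$, and let $\ell_n\ge\varepsilon_n^{-20}$ be arbitrary. For any finite collection of times $s_i<t_i$ and functions $f_i\in\mathcal C$,*
$$\big(\Phi^{\varepsilon_n,\ell_n}_{s_i,t_i}f_i\big)_i\ \Longrightarrow\ \big(\Phi^{\mathcal L}_{s_i,t_i}f_i\big)_i$$
*in law, for the locally uniform topology.*

Since $\ell_n$ is arbitrary, this is a statement about each small fixed $\varepsilon$ and all large times. Let $\ell_\varepsilon(t)$ be the inverse function of $\tau_\varepsilon$, and let $F_1$ be the GOE Tracy–Widom distribution function.

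**Corollary 1.3.** *Let $h$ solve (1.1) with $h(0,\cdot)=0$. For every $\kappa>0$ there is $\varepsilon_0>0$ such that, for each $\varepsilon\le\varepsilon_0$,*
$$\sup_{t\ge\varepsilon^{-50}}\ \sup_{z\in\mathbb R}\ \Big|\,\mathbb P\Big(\frac{h(t,0)-tH(0)}{\ell_\varepsilon(t)^{1/2}}\le z\Big)-F_1(2^{2/3}z)\Big|\le\kappa,$$
*and $t^{2/3-\kappa}\le\operatorname{Var}h(t,0)\le t^{2/3+\kappa}$ for all sufficiently large $t$.*

### 1.2 Earlier work

The theorem of [HQ18] has been extended to non-polynomial $F$ [HX19], to other smoothing mechanisms and noises [KWX24], and to discrete rules [AC22]. For models with explicit invariant measures, see [GP16, Yan25]. These works all concern the scale of the KPZ equation. For directed polymers, Tracy–Widom limits have been obtained in polynomial windows beyond that scale [KQ18]. The exponent $1/3$ is known for some non-integrable models with product invariant measures, under convexity assumptions [LNS23, KSZ26].

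As reported in [KSZ26], very recent preprints of Armstrong and of Bou-Rabee, Yang and Zhang announce convergence to the directed landscape for certain first- and last-passage models. We know these works only through that report. It says that the last-passage argument involves a Brownian limit for Busemann increments, so Section 7 may overlap with it. We claim no priority for the principle that Brownian invariance identifies the limit.

Passage-time models are variational by definition. So are the convex Hamilton–Jacobi equations for which KPZ behaviour is conjectured in [BK18]. Equation (1.1) with non-convex $F$ has no such structure, and the main new point here is that the noise creates it (Proposition 4.1).

Several ideas below are borrowed.

- The use of Stein's method with two paths in Section 3 comes from Gu and Quastel [GQ24], who treat the white noise KPZ equation.
- Variance identities by Gaussian integration by parts appear in [Pim22].
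- Bounding characteristics by comparing nearby slopes goes back to [CG06, BS10].
- The cumulant computation in Lemma 7.1 is a version of the Rains–EJS identity [EJS20].
- Exchanging one time slab at a time is the strategy of Dauvergne and Zhang [DZ24], whose main theorem we also use.

### 1.3 Possible generalisations

The following are not proved here.

1. **Exact convergence at fixed $\varepsilon$.** Strong universality predicts that the distance in Corollary 1.3 tends to zero as $t\to\infty$. We show only that it stays below a quantity which vanishes with $\varepsilon$. The loss comes from the error term in (3.2).
2. **The nonlinearity.** One expects $\lambda(0)\neq0$ to suffice. We need a sign at every tilt, because all local slopes eventually occur. We also need $F$ to be Lipschitz, which excludes the polynomials of [HQ18].
3. **The noise.** It is white in time, whereas [HQ18] also mollifies in time.

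The exponents $20$ and $50$ have not been optimised.

### 1.4 Standing assumptions and terminology

Throughout, $\varepsilon$ is small and $\varepsilon\|F'\|_\infty\le1$. Constants in $\lesssim$ do not depend on $\varepsilon$, on time or on the scale. They may depend on moment exponents and on a bound for the deterministic slopes involved.

After subtracting the solution of the linear equation, (1.1) becomes a classical parabolic equation with Lipschitz nonlinearity. Hence $\Phi_{s,t}$ is well defined, preserves order and commutes with adding constants. Convergence in $\mathcal C$ means locally uniform convergence together with a uniform linear bound.

Write $u=\partial_xh$. The *characteristic* of $h$ from $p=(t,x)$ is the diffusion $(X_s)_{s\le t}$ which starts at $X_t=x$ and runs backwards in time with generator $\partial_x^2+b\,\partial_x$, where $b=\varepsilon F'(u)$. Averages over characteristics at fixed noise are denoted by $\mathbf E$ and $\mathbf P$. The norm $\|\cdot\|_p$ averages over all the randomness.

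Linearising (1.1) shows that the derivative of $h(p)$ with respect to the initial condition is the law of $X_0$. Likewise, its Malliavin derivative is $D_{s,y}h(p)=\mathbf E\rho(X_s-y)$.

Let $B$ be the Gaussian process with $B(0)=0$ and $B'=2^{-1/2}\rho*\xi_0$, where $\xi_0$ is an independent spatial white noise. Put $B^\theta(x)=B(x)+\theta x$. Brownian motions on the line have variance $2$ per unit length, as does $B$ at large scales.

## 2 Methodology

The argument has four steps.

First, translation invariance of the noise gives an integration by parts formula with a kernel built from two characteristics. Everything after their first meeting cancels by symmetry. The kernel is therefore within $O(\varepsilon)$ of its Brownian value, at all distances and all times (Section 3).

Second, we show that $\Phi_t$ commutes with taking maxima, up to an error polylogarithmic in $t$ (Section 4). The error is an integral of $F''(u)$ against a weight. Although this weight depends on the entire history, it barely changes when the noise is varied locally. So $F''$ can be replaced by its Gaussian average.

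Third, these two facts control fluctuations and characteristics in terms of $H$, and they force $H$ to be nearly parabolic at every small slope (Section 5).

Finally, every subsequential limit is local, commutes with maxima and preserves Brownian motion (Section 6). Section 7 shows that such a flow has the transition probabilities of the KPZ fixed point.

## 3 An integration by parts formula

Let $S(x)=\frac12\int_0^xR$, so that $S(x)=\operatorname{sign}x$ for $|x|\ge2$. Let $h$ start from $f_0+\sigma B$, with $f_0$ deterministic and Lipschitz, and $\sigma\in\{0,1\}$. For points $p,p'$ with times $t,t'$, take independent characteristics $X,X'$. Put $t_*=t\wedge t'$ and
$$Q(p,p')=\mathbf E\Big[\int_0^{t_*}R'(X_s-X'_s)\,ds+\sigma S(X'_0-X_0)\Big].$$

**Lemma 3.1.** *Let $G=g(h(p_1),\dots,h(p_n))$, where $g$ is $C^1$ with polynomially bounded gradient and is invariant under adding a common constant to its arguments. Then*
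$$\mathbb E\big[(u(p)-\mathbf Ef_0'(X_0))\,G\big]=\sum_i\mathbb E\big[\partial_ig\;Q(p,p_i)\big].\tag{3.1}$$
*Moreover $|Q|\lesssim1$. If $\sigma=1$, then*
$$\big|Q(p,p')-\mathbf ES(X'_{t_*}-X_{t_*})\big|\lesssim\varepsilon\,\mathbf P\big(|X_s-X'_s|\le2\text{ for some }s\in[0,t_*]\big).\tag{3.2}$$

*Proof.* By approximation we may take $f_0$ smooth. Suppose first that $\sigma=0$.

Replacing $\xi$ by $\xi(\cdot,\cdot+a)$ gives the same value of $h(p)$ as moving $p$ by $a$ and replacing $f_0$ by $f_0(\cdot-a)$. The derivative at $a=0$ is therefore $u(p)-\mathbf Ef_0'(X_0)$. On Wiener chaos, this derivative is the second quantisation of $-\partial_y$. Its pairing with $G$ is thus $\mathbb E\langle-\partial_yDh(p),DG\rangle$, as one checks on each chaos. Since $\int\rho'(X-y)\rho(X'-y)\,dy=R'(X-X')$, this is (3.1).

Put $Z=X'-X$. Its martingale part has generator $2\partial^2$, and $2S''=R'$. Stop $Z$ at its first zero or at time $0$, whichever comes first. Itô's formula gives
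$$\mathbf E\int R'(X-X')\,ds=\mathbf ES(Z_{t_*})-\mathbf ES(Z_{\rm stop})+\mathbf E\int S'(Z)\big(b(X')-b(X)\big)\,ds,\tag{3.3}$$
where both integrals run until stopping.

After they meet, $X$ and $X'$ are exchangeable. As $R'$ and $S$ are odd, the rest of the paths contributes nothing to $Q$. The drifts are bounded, so whenever $|Z|\le2$ the paths meet within unit time with probability bounded below. The expected time spent in $\{|Z|\le2\}$ before stopping is therefore at most a constant times the probability of visiting this set. Since $|b|\lesssim\varepsilon$, both bounds on $Q$ follow, for either value of $\sigma$.

It remains to prove (3.1) for $\sigma=1$. Run the linear equation from zero on $[-N,0]$, add $f_0$ at time $0$, and then switch on $F$. The argument above applies, with zero drift at negative times. By Itô's formula, negative times contribute $\mathbf ES(Z_0)-\mathbf ES(Z_{-N})$ to the kernel. As $N\to\infty$ the last term vanishes, and the linear solution converges to $B$ modulo constants. $\square$

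**Corollary 3.2.** *The following hold uniformly in $t$.*

(a) *$\|h(t,y)-h(t,x)\|_p\le C\operatorname{Lip}(f_0)|y-x|+C\sqrt{p|y-x|}$. If $f_0=\theta x$, the increment minus $\theta(y-x)$ is bounded by the last term alone. In that case, for $0<\vartheta\le1$,*
$$\Big\|\sup_x\big(|h(t,x)-h(t,0)-\theta x|-\vartheta|x|\big)\Big\|_p\lesssim\vartheta^{-1}.$$

(b) *The variable $\sup_z|u(t,z)|/\langle z-y\rangle$ has Gaussian tails, uniformly in $y$.*

(c) *Start from $B^\theta$. As $\varepsilon\to0$ and $\ell\to\infty$, the process $\ell^{-1/2}(h(t,\ell x)-h(t,0)-\theta\ell x)$ converges in law to Brownian motion.*

(d) *Start from $B^\theta$, put $Y=h(t,0)$, and let $X$ be the characteristic from $(t,0)$. For even $p\geq2$,*
$$\|Y-\mathbb EY\|_p^2\lesssim1+\|X_0\|_p,\qquad t\lesssim1+\|X_0\|_2^2.$$

*Proof.* (a) Integrate (3.1) over $[x,y]$, with $G$ an odd power of the increment, and use $|Q|\lesssim1$. The supremum bound follows by chaining.

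(b) For $t\ge1$, subtract the linear solution $\Psi$ started from zero at time $t-1$. By Duhamel's formula and Gronwall's inequality, the weighted supremum of $u$ is controlled by those of $h(t-1,\cdot)-h(t-1,y)$ and $\partial_x\Psi$. Both have Gaussian tails. For $t<1$, use the derivative of the initial condition instead.

(c) For a test function $\phi$, let $Z=\ell^{-1/2}\int\phi(x/\ell)(u-\theta)\,dx$. By (3.1) and (3.2),
$$\mathbb E[Zg(Z)]=2\|\phi\|_{L^2}^2\,\mathbb Eg'(Z)+o(1)\|g'\|_\infty.$$
Stein's lemma identifies the limit, and (a) gives tightness.

(d) The field $J(x)=h(t,x)-h(0,x)$ is stationary and mixing, and $J(0)=Y$. By (3.1), we have $\partial_x\mathbb E[J(x)g(Y)]=\mathbb E[g'(Y)\Xi(x)]$, where
$$\Xi(x)=Q((t,x),(t,0))-Q((t,x),(0,0))-Q((0,x),(t,0))+Q((0,x),(0,0)).$$

For $x>10$, the four kernels equal $-1$ up to errors that we now bound. If the characteristics from $(t,0)$ and $(t,x)$ come within distance $2$, then with probability bounded below they either meet or end within distance $3$. Let them coalesce upon meeting. In both cases one of them is displaced by at least $x/3$. Hence $|\Xi(x)|\lesssim N_0+N_x$, where $N_z$ is the $\mathbf P$-probability that the characteristic from $(t,z)$ is displaced by at least $x/3$.

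By Markov's inequality, $\|N_z\|_{p/2}\lesssim1\wedge(\|X_0\|_p/x)^2$. Take $g(Y)=(Y-\mathbb EY)^{p-1}$, integrate over $x>0$ and apply Hölder's inequality. This gives the first bound.

Taking $g(Y)=Y$ gives $\int|\operatorname{Cov}(J(x),J(0))|\,dx\lesssim1+\|X_0\|_2^2$. On the other hand, $\int\mathbb ED_{s,y}Y\,dy=2$ for every $s<t$. The first chaos alone therefore contributes $4t$ to $\lim_{L\to\infty}L^{-1}\operatorname{Var}\int_0^LJ$. $\square$

## 4 Convexity restored by the noise

Fix $T\ge1/\varepsilon$ and set
$$\Gamma=\varepsilon^{-1}(\log T)^{\nu+3}.$$
In this section and the next, an event holds *with overwhelming probability* if it fails with probability $O(T^{-K})$ for every $K$.

Let $f=f_0+\sigma B$ be as in Section 3. Let $h$ and $h'$ be the solutions started from $f$ and $f+\vartheta x$, driven by the same noise, and let $w=h'-h$.

**Proposition 4.1.** *Let $t\le T$, and evaluate all solutions at $(t,0)$. Let $X$ be the characteristic of $h$ from this point.*

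(a) *For each $c\in\mathbb R$, with overwhelming probability,*
$$0\le\Phi_t\big(f+(\vartheta x-c)_+\big)-\max(h,h'-c)\le\Gamma.$$

(b) *$\|(\vartheta X_0)_+\|_p\lesssim\|w_+\|_p+\Gamma$.*

(c) *For $a\in[0,1]$, we have $\mathbb E\,\Phi_t(f+a\vartheta x)\le(1-a)\mathbb Eh+a\mathbb Eh'+C\Gamma$.*

*Proof.* By reflection assume $\vartheta>0$. The maximum principle then gives $\partial_xw>0$. Put $\beta=c_1\varepsilon(\log T)^{-\nu}$ and $\Gamma_1=C_1(\log T)^2$, with $c_1$ small and $C_1$ large. For $a\in(0,1]$ define
$$\psi(v)=a\beta^{-1}\log\big(1+e^{\beta(v-c)}\big),\qquad\Delta=\Phi_t\big(f+\psi(\vartheta x)\big)-h-\psi(w+\Gamma_1).$$
We claim that
$$\mathbb E[G\Delta]\le C_K\,a\,T^{-K}\tag{4.1}$$
for every $K$, both for $G=1$ and for $G=\min(e^{\varepsilon\Delta},T^K)$. The constant does not depend on $a$ or $c$.

*Step 1: interpolation.* Let $s_0$ be a large constant, fixed in Step 3. Call $[0,s_0+2]\cup[t-3,t]$ the boundary layer. Let $\omega(s)$ start from $0$, increase at a constant rate of order $C_1(\log T)^2$ in the boundary layer, and stay constant elsewhere, with $\omega(t)\le\Gamma_1$. Set
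$$k_s=h_s+\psi(w_s+\omega(s)),\qquad q=\psi'(w_s+\omega(s)),\qquad\mathcal Y(s)=\Phi_{s,t}(k_s)(0).$$
Then $\Delta\le\mathcal Y(0)-\mathcal Y(t)$.

Let $m_s$ be the density at time $s$ of the characteristic from $(t,0)$ of the solution started from $k_s$ at time $s$. The derivative $\mathcal Y'$ is the integral against $m_s$ of the amount by which $k$ fails to solve (1.1). Writing $u'=\partial_xh'$, we have
$$(1-q)F(u)+qF(u')-F(u+q\partial_xw)=(\partial_xw)^2\int_0^1\mathfrak g_q(v)F''(U)\,dv,$$
where $U=u+v\partial_xw$ and $\mathfrak g_q(v)=(v\wedge q)(1-v\vee q)$. Also $\psi''\le\beta q(1-q)=2\beta\int_0^1\mathfrak g_q$. Therefore
$$-\mathcal Y'(s)\le\int\!\!\int_0^1\Omega\,\big(2\beta-\varepsilon F''(U)\big)\,dv\,dy-\omega'\!\int m_sq\,dy,\qquad\Omega=m_s\,(\partial_xw)^2\,\mathfrak g_q(v).\tag{4.2}$$

Note that $\mathfrak g_q\le q\le a$, and that $m_s$ has Gaussian tails beyond $|y|=T^2$. By Corollary 3.2(b), $|\partial_xw|\le2\log T$ on $|y|\le T^2$ with overwhelming probability. So in the boundary layer the last term of (4.2) dominates, up to an error allowed in (4.1).

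*Step 2: varying one Gaussian coordinate.* Fix $s$ outside the boundary layer, and fix $y$ and $v$. With $P$ the heat kernel, put
$$e(r,z)=\mathbf 1_{[s-s_0,s]}(r)\,(\partial_xP_{s-r}*\rho)(y-z),\qquad\zeta=\xi(e).$$
The variance $\|e\|^2$ of $\zeta$ tends to $C_0$ as $s_0\to\infty$. Write $\xi=\xi^\perp+\zeta e/\|e\|^2$, and let a dot denote differentiation in $\zeta$. Constants may now depend on $s_0$.

The derivative of any solution solves the linearised equation, with a smooth source that has Gaussian decay around $y$. By Duhamel's formula, at times in $[s-s_0,s]$,
$$|\dot h|+|\dot u|+|\dot h'|+|\dot u'|\lesssim e^{-c|z-y|^2}.$$
In the linear equation one would have $\dot u(s,y)=1$ exactly. Hence $\dot U=1+O(\varepsilon)$ at $(s,y)$. The maximum principle gives $|\dot\Delta|\lesssim1$, so $|\dot G|\lesssim\varepsilon G$.

Let $\mathcal G$ be the event that, at $\zeta=0$, one has $|u(s,z)|+|u'(s,z)|\le\langle z-y\rangle\log T$ for all $z$. This event does not depend on $\zeta$, and it has overwhelming probability. We show that on $\mathcal G$,
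$$|\dot\Omega|\lesssim\varepsilon(1+|\zeta|)\,\Omega.\tag{4.3}$$
There are three factors to consider.

- Both $\log q$ and $\log(1-q)$ are $\beta$-Lipschitz in $w$, so $|\dot{\mathfrak g}_q|\lesssim\beta\,\mathfrak g_q$.

- The positive function $\pi=\partial_xw$ solves $\partial_r\pi=\partial_x^2\pi+\partial_x(\bar b\pi)$, with $\bar b=\varepsilon\int_0^1F'(u+v\pi)\,dv$. Thus $\dot\pi(s,y)=-\iint\partial_zp\,\dot{\bar b}\,\pi$, where $p(r,z)$ is the fundamental solution from $(r,z)$ to $(s,y)$. The function $\dot{\bar b}$ vanishes before time $s-s_0$ and is $O(\varepsilon e^{-c|z-y|^2})$ afterwards. Lemma A.1(i), in reversed time, gives $|\dot\pi(s,y)|\lesssim\varepsilon\pi(s,y)$.

- Let $V$ be the derivative of the solution started from $k_s$, and let $m$ be the density of its characteristic. Let $p$ solve its linearised equation from $\delta_y$ at time $s$. Then $m_s(y)=p(t,0)$, so
$$|\dot m_s(y)|\lesssim\varepsilon\int_s^t\!\!\int m\,|\partial_zp|\,|\partial_zV|.$$
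At time $s$ we have $V=\dot h+q\dot w$. On $\mathcal G$ we have $\beta|\partial_xw|\lesssim\langle z-y\rangle+|\zeta|$. It follows that $|V|+|\partial_zV|\lesssim(1+|\zeta|)e^{-c|z-y|^2}$ at time $s$, and, with a smaller $c$, up to time $s+1$. The two parts of Lemma A.1 give $|\dot m_s(y)|\lesssim\varepsilon(1+|\zeta|)m_s(y)$.

This proves (4.3).

*Step 3: averaging.* Let a subscript $0$ denote values at $\zeta=0$. On $\mathcal G$,
$$G\Omega=(G\Omega)_0\,e^{O(\varepsilon(1+\zeta^2))},\qquad U=U_0+\zeta+O(\varepsilon|\zeta|).$$
Use the bounds on $F''$ and $F'''$, together with $\langle U_0+z\rangle^{-\nu}\lesssim\langle U_0\rangle^{-\nu}\langle z\rangle^\nu$. Integrating over $\zeta$ gives
$$\mathbb E_\zeta[G\Omega F''(U)]=(G\Omega)_0\Big(2\lambda(U_0)+\big(o_{s_0}(1)+O(\varepsilon)\big)\langle U_0\rangle^{-\nu}\Big).$$

Choose $s_0$ large and then $\varepsilon$ small. Since $|U_0|\le\log T$, the right side is at least $c(\log T)^{-\nu}\mathbb E_\zeta[G\Omega]$. For $c_1$ small we obtain
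$$\mathbb E\big[\mathbf 1_{\mathcal G}\,G\,\Omega\,(2\beta-\varepsilon F''(U))\big]\le0.$$
Outside the boundary layer, $m_s$ is bounded deterministically and has Gaussian tails. So the complement of $\mathcal G$ contributes $O(aT^{-K})$ after integration in $s,y,v$. This proves (4.1).

*Step 4: conclusions.* For (a), the lower bound is the comparison principle. Take $a=1$. Then $\Delta$ differs from the quantity in (a) by at most $\Gamma_1+2/\beta\le\Gamma/2$. In particular $\Delta\ge-\Gamma$. With the second choice of $G$, (4.1) gives $\mathbb E[G\Delta_+]\lesssim\Gamma$. Hence $\mathbb P(\Delta>K\varepsilon^{-1}\log T)\lesssim\Gamma T^{-K}$, which proves (a).

For (b), take $G=1$, divide by $a$ and let $a\to0$. This gives
$$\mathbb E\,\mathbf E(\vartheta X_0-c)_+\le\mathbb E\,\beta^{-1}\log\big(1+e^{\beta(w+\Gamma_1-c)}\big)+O(T^{-K}).$$
Integrate against $c^{p-2}dc$ over $[0,T^2]$, for $p\ge2$. Larger values of $c$ are controlled by the boundedness of the drift.

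For (c), take $G=1$ and let $c\to-\infty$. $\square$

## 5 The growth speed

Let $Y_t^\theta=\Phi_t(B^\theta)(0)$, and let $X_t^\theta$ be the position at time $0$ of its characteristic. We drop the index $t$ when it is fixed. Since $\partial_\theta Y^\theta=\mathbf EX^\theta$,
$$\|Y^{\theta'}-Y^\theta\|_p\le|\theta'-\theta|\sup_{\theta''\in[\theta,\theta']}\|X^{\theta''}\|_p.\tag{5.1}$$
The bound on the drift gives $\|X^\theta\|_p\lesssim1+t$ and $|\mathbf EX^\theta|\lesssim\varepsilon t$.

### 5.1 A priori bounds

**Lemma 5.1.** *Let $t\le T$, $0<\vartheta\le1$ and $L\ge0$. There is a random variable $\mathcal E$ with $\|\mathcal E\|_p\lesssim\Gamma$ such that, whenever $|g-B^\theta|\le Z+\vartheta(|x|-L)_+$ for some constant $Z$,*
$$|\Phi_tg(0)-Y^\theta|\le Z+\sum_\pm\big(Y^{\theta\pm\vartheta}-Y^\theta-\vartheta L\big)_++\mathcal E.$$

*Proof.* Write $\chi_L=\vartheta(|x|-L)_+$. By comparison it suffices to treat $g=B^\theta\pm\chi_L$. The left side is then $O(T)$, so it suffices to argue with overwhelming probability.

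Applying Proposition 4.1(a) once on each side of the origin gives
$$\Phi_t(B^\theta+\chi_L)(0)\le\max\big(Y^\theta,\,Y^{\theta\pm\vartheta}-\vartheta L\big)+2\Gamma,$$
$$Y^\theta\le\max\big(\Phi_t(B^\theta-\chi_{L'})(0),\,Y^{\theta\pm\vartheta}-\vartheta L'\big)+2\Gamma.$$
The first line is the required upper bound.

The second line holds simultaneously for all $L'$ such that $\vartheta(L'-L)$ is an integer in $[0,T^2]$. Choose the least such $L'$ with $\max_\pm Y^{\theta\pm\vartheta}-\vartheta L'+2\Gamma<Y^\theta$. Then $\Phi_t(B^\theta-\chi_{L'})(0)\ge Y^\theta-2\Gamma$. Since $\chi_L\le\chi_{L'}+\vartheta(L'-L)$, the lower bound follows. $\square$

Apply the lemma with $L=0$ to $g=h(nt,\cdot)-h(nt,0)$, where $h$ is a solution from a copy of $B^\theta$, driven by independent noise. Corollary 3.2(a) and (5.1) give, uniformly in $n$,
$$\big|\mathbb EY^\theta_{(n+1)t}-\mathbb EY^\theta_{nt}-\mathbb EY^\theta_t\big|\lesssim\vartheta^{-1}+\vartheta\sup_{|\theta'-\theta|\le\vartheta}\|X_t^{\theta'}\|_1+\Gamma.\tag{5.2}$$

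Taking $\vartheta=t^{-1/2}$ and $T=t$ shows that $t^{-1}\mathbb EY_t^\theta$ converges. By Lemma 5.1 its limit is the speed $H(\theta)$ of the introduction. Summing over $n$ shows that the right side of (5.2) also bounds $|\mathbb EY_t^\theta-tH(\theta)|$. The function $\Lambda$ is even by symmetry and convex by Proposition 4.1(c), and it satisfies $\Lambda(\theta)\lesssim\varepsilon|\theta|$.

Call a pair $(t,\eta)$ *balanced*, with constant $A$, if $t\le T$, $\Gamma\eta\le1$ and
$$t\le A\eta^{-9/2},\qquad t\Lambda(\theta)\le A\eta^{-1}\langle\theta/\eta\rangle^{7/2}\quad\text{for all }\theta.$$
Directly from the definition, if $(t,\eta)$ is balanced and $\delta\le1$, then
$$(\delta t,\eta')\text{ is balanced whenever }\eta\le\eta'\le\delta^{-2/9}\eta\text{ and }\Gamma\eta'\le1.\tag{5.3}$$

**Proposition 5.2.** *Let $(t,\eta)$ be balanced and let $|\theta|\lesssim\eta$. Constants may depend on $A$.*

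(a) *We have $\|X^\theta\|_p\lesssim\eta^{-2}$ and $\|Y^\theta-tH(0)\|_p\lesssim\eta^{-1}$. For $\vartheta=\eta$, the sum in Lemma 5.1 has $L^p$ norm $O\big(\eta^{-1}(1+L\eta^2)^{-N}\big)$ for every $N$.*

(b) *If $\Gamma\eta^{2/3}\le1$, then $\|\sup_{s\le t}|Y_s^\theta-sH(0)|\,\|_p\lesssim\eta^{-1}$.*

(c) *Along any sequence with $\varepsilon\to0$ and $\Gamma\eta\to0$, we have $\mathbb EY^\theta-tH(\theta)=o(\eta^{-1})$.*

*Proof.* (a) Let $\mathfrak d\ge1$ be minimal such that $1+\|X^\theta\|_p\le\mathfrak d\,\eta^{-2}\langle\theta/\eta\rangle^{5/2}$ for all $\theta\in\mathbb R$. For $|\theta|\ge1$, the trivial bound shows that this holds with a constant in place of $\mathfrak d$.

For $|\theta|\le3$, use Corollary 3.2(d), and use (5.2) with $\vartheta=\eta\langle\theta/\eta\rangle^{-5/4}\mathfrak d^{-1/2}$. This gives
$$\|Y^\theta-tH(\theta)\|_p\lesssim\mathfrak d^{1/2}\eta^{-1}\langle\theta/\eta\rangle^{5/4}.$$
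For $|\theta|\le1$, apply Proposition 4.1(b) with $\vartheta=\pm\eta\langle\theta/\eta\rangle$. We obtain
$$\eta\langle\theta/\eta\rangle\|X^\theta\|_p\lesssim t\Lambda(|\theta|+|\vartheta|)+\mathfrak d^{1/2}\eta^{-1}\langle\theta/\eta\rangle^{5/4}+\Gamma.$$
Thus $\mathfrak d\lesssim1+\mathfrak d^{1/2}$, so $\mathfrak d\lesssim1$. The last assertion follows from (5.1) and Markov's inequality.

(b) Combine (5.3), part (a), Lemma 5.1 and Corollary 3.2(a). They show that increments of $Y_s^\theta-sH(0)$ over a time $\delta t$ have $L^p$ norm $O(\delta^{2/9}\eta^{-1}+\Gamma)$. Oscillations over unit time have bounded moments, by Corollary 3.2(b). Dyadic chaining gives the bound $\eta^{-1}+\Gamma t^{2/p}$, which suffices for large $p$.

(c) Let $g$ be as in (5.2). By Corollary 3.2(a) and (c), it can be coupled with $B^\theta$ so that $|g-B^\theta|\le Z+\eta(|x|-L)_+$ with $\mathbb EZ=o(\eta^{-1})$. This holds uniformly in $n$, for any fixed value of $L\eta^2$. Use Lemma 5.1 and part (a), and then let $L\eta^2\to\infty$. The left side of (5.2) is therefore $o(\eta^{-1})$. $\square$

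### 5.2 The speed is nearly parabolic

**Proposition 5.3.** *For $\varepsilon$ small, $0<\eta\le\varepsilon^9$ and $K\ge1$,*
$$\Lambda(\eta)\gtrsim\eta^{7/2},\qquad\Lambda(K\eta)\lesssim K^{7/2}\Lambda(\eta).$$
*As $\varepsilon\to0$, we have $\Lambda(K\eta)/\Lambda(\eta)\to K^2$, locally uniformly in $K\in\mathbb R$ and uniformly in $\eta\le\varepsilon^9$.*

*Proof.* Call $\eta\le\varepsilon^2$ *good* if $\Lambda(\eta)\ge\eta^{7/2}$ and $\Lambda(K\eta)\le2K^{7/2}\Lambda(\eta)$ for all $K\ge1$. We always take $T=\eta^{-5}$, so that $\Gamma\eta\to0$ uniformly as $\varepsilon\to0$.

*There is a good slope in $[\varepsilon^9,\varepsilon^2]$.* Suppose not, and consider the maximum of $\Lambda(\theta)\theta^{-7/2}$ over $\theta\ge\varepsilon^9$. Either it is less than $1$, or it is attained above $\varepsilon^2$. In both cases it is at most $A'=C\varepsilon^{-4}$. With $\eta=\varepsilon^9$ and $t=\eta^{-9/2}/A'$, the pair $(t,\eta)$ is balanced with constant $1$. Corollary 3.2(d) and Proposition 5.2(a) then give $t\lesssim\eta^{-4}$. This says $\varepsilon^{-1/2}\lesssim1$, which is false for small $\varepsilon$.

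*The limit holds along good slopes.* Take a sequence of good slopes with $\varepsilon\to0$, and put $t=1/(\eta\Lambda(\eta))$. Then $(t,\eta)$ is balanced. Along a subsequence, the convex functions $K\mapsto\eta t\Lambda(K\eta)$ converge to an even function $\Lambda_\infty$ with $\Lambda_\infty(0)=0$ and $\Lambda_\infty(1)=1$.

Fix a small $\delta$, and put $\eta'=\delta^{-2/9}\eta$ and $L=\delta^{3/7}\eta^{-2}$. Then $(\delta t,\eta')$ is balanced and $L\eta'^2=\delta^{-1/63}$.

For $\theta=K\eta$ with $K$ bounded, modify $B^\theta$ by making it constant on each side of $[-2L,2L]$. Run the equation for time $\delta t$, evaluate at $0$, subtract $\delta tH(0)$, and truncate at $\pm\sqrt L$. Call the result $\hat Y^\theta$. Lemma 5.1 and Proposition 5.2(a) and (c) give, uniformly for bounded $K$,
$$\limsup\big|\eta\,\mathbb E\hat Y^{K\eta}-\delta\Lambda_\infty(K)\big|=O(\delta^2).$$

Changing $\theta$ amounts to shifting $\xi_0$ by a constant on an interval of length $O(L)$. The Cameron–Martin formula therefore gives
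$$\big|\partial_K^4\,\eta\,\mathbb E\hat Y^{K\eta}\big|\lesssim(L\eta^2)^{5/2}=\delta^{15/14}.$$
Divide by $\delta$ and let $\delta\to0$. On every compact interval, $\Lambda_\infty$ is then a uniform limit of cubic polynomials. Being even and normalised, it equals $K^2$.

*Induction.* For small $\varepsilon$, the previous step shows that $\eta/2$ is good whenever $\eta$ is. For $K\le2$ this uses the limit $K^2$. For $K\ge2$ it uses $2^{-7/2}<1/4$. Hence every $\eta\le\varepsilon^9$ is within a factor $2$ of a good slope, and all the assertions follow. $\square$

## 6 Limit flows

Fix sequences as in Theorem 1.2. Write $\Phi^n=\Phi^{\varepsilon_n,\ell_n}$, $\eta=\ell_n^{-1/2}$ and $T=\ell_n^3$. By Proposition 5.3, for each fixed $\delta>0$ and large $n$,
$$(\delta\tau,\delta^{-1/3}\eta)\text{ is balanced, with a constant independent of }\delta.\tag{6.1}$$
Let $\mathbb T$ be a countable $\mathbb Q$-vector subspace of $\mathbb R$ containing $1$ and the times in the theorem. Let $\mathcal P\subset\mathcal C$ be the countable set of piecewise linear functions with finitely many pieces and rational parameters.

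From now on $\delta\downarrow0$ is a macroscopic time. A quantity is *negligible* if it is $O(\delta^K)$ for every $K$. Set
$$\kappa=\tfrac1{100},\qquad r=\delta^{2/3-\kappa}.$$
We write $dW$ for the collection of increments of a process $W$.

**Definition 6.1.** A family of pairs $(W,W')$ of continuous processes, indexed by $\delta$, is *regular of sign $\pm$* if the following hold, where $J=W'-W$.

- **(R1)** Both $W$ and $W'-W'(0)$ are Brownian motions, and $(dW,J)$ is stationary.
- **(R2)** $\|J(0)\|_p\lesssim\delta^{1/3}$ for all $p$.
- **(R3)** To an interval attach $dW$ on it, together with $J$ at those of its points that lie at distance at least $r$ from its ends. For up to three non-overlapping subintervals of $[-1/\delta,1/\delta]$, the joint law of these data is within negligible total variation of a product law.
- **(R4)** Fix $N\ge1$, and let $\mathcal E_\theta$ be the Cameron–Martin density that adds slope $\theta$ to $W$ on $[-Nr,Nr]$. Then $\mathbb E[J(0)\mathcal E_\theta]\mp\delta\theta^2/4$ is negligible, uniformly in $|\theta|\le1$.

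**Proposition 6.2.** *Every subsequence has a further subsequence along which $\Phi^n$ converges, in the sense of Theorem 1.2, to random maps $\Phi^\infty_{s,t}:\mathcal C\to\mathcal C$, for $s<t$ in $\mathbb T$. These have the following properties.*

(a) *They are continuous, preserve order, commute with constants and satisfy the composition rule. They are independent over disjoint time intervals, and their law is invariant under translations in space and time.*

(b) *$\Phi^\infty_{s,t}(f\vee g)=\Phi^\infty_{s,t}f\vee\Phi^\infty_{s,t}g$.*

(c) *Let $W$ be an independent Brownian motion. Then $\Phi^\infty_{s,t}W(0)$ and $\sup_y\big(\Phi^\infty_{s,t}(|\cdot|/2)(y)-|y|\big)$ have moments of all orders, uniformly for bounded $t-s$.*

(d) *The pairs $(W,\Phi^\infty_{0,\delta}W)$ are regular of sign $+$.*

*Proof.* Let $f\in\mathcal P$. Lemma 5.1 and Proposition 5.2 bound $\Phi^n_{s,t}f(0)$ in every $L^p$. Corollary 3.2(a) controls its increments and its linear growth constant. Pass to a joint limit in law of this countable family.

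Proposition 4.1(a) yields, for $k\in\mathcal P$ and rational $z$ and $A>0$,
$$\Phi^\infty k=\Phi^\infty\big(k-A(x-z)_+\big)\vee\Phi^\infty\big(k-A(z-x)_+\big).$$
Apply this successively to $k=f\vee g$ at the points where $f$ and $g$ cross. For large $A$, each resulting piece lies below $f$ or below $g$. This proves (b) on $\mathcal P$.

Now let $|f|\le A(1+|x|)$. We can sandwich $f$ between functions $f^\pm\in\mathcal P$, with a fixed linear bound, such that
$$f^+\le\max\big(f^-+j^{-1},\ A'x-j,\ -A'x-j\big).$$
Here $A'$ is fixed and $j$ is arbitrarily large. The same $f^\pm$ sandwich all functions with the same linear bound that are close enough to $f$ on a large interval. By (b), $\Phi^\infty f^+-\Phi^\infty f^-\to0$ locally uniformly as $j\to\infty$.

Hence $\Phi^\infty$ extends continuously to $\mathcal C$. By comparison, $\Phi^nf_n$ converges to $\Phi^\infty f$ whenever $f_n$ converges to $f$ in $\mathcal C$, including for random $f_n$. This gives (a), (b) and (c).

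For (d), property (R1) follows from Corollary 3.2(c). Property (R2) follows from (6.1) and Proposition 5.2(a). Propositions 5.2(c) and 5.3 give
$$\mathbb E\,\Phi^\infty_{0,\delta}(W+\theta x)(0)=\delta\theta^2/4.$$
By Lemma 5.1 and Proposition 5.2(a), removing the slope outside $[-Nr,Nr]$ changes this negligibly. That is (R4).

For (R3) we return to microscopic variables. Put $L=r\ell_n/8$ and $\vartheta=\delta^{-1/3}\eta$. Let $h$ and $\tilde h$ start from $B$ and $\tilde B$, and suppose that their noises $(\xi,\xi_0)$ agree on $|x|\le4L$. Using the noise of $h$, let $h^\pm$ start from $B\pm\vartheta x-\vartheta L$, and let $k$ start from $B+\vartheta(|x|-L)_+$.

Note that $\vartheta L=\delta^{-\kappa}\vartheta^{-1}/8$. By Proposition 5.2(b) and stationarity, outside an event of negligible probability,
$$\tilde h(s,\pm2L)\le h^\pm(s,\pm2L)\le k(s,\pm2L)\qquad\text{for all }s\le\delta\tau.$$
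The comparison principle in the strip $|x|\le2L$ then gives $\tilde h\le k$ there.

In a joint scaling limit, $k=h\vee h^+\vee h^-$ by (b). The differences $h^\pm-h$ are monotone in space. By Proposition 5.2(a), outside an event of negligible probability, they are negative at time $\delta$ on $|x|\le\delta^{2/3}$. So $\tilde h\le h$ on that interval, and by symmetry $\tilde h=h$.

Finally, for each interval in (R3), keep the noises inside it and replace them outside by an independent copy, using different copies for different intervals. The resulting data are independent. A union bound shows that, in the limit, they equal the original data outside an event of negligible probability. $\square$

We need the same facts for the directed landscape. We use its scaling, shear, translation and time-reversal symmetries [DOV22, Lemma 10.2], and the invariance of Brownian motion modulo constants [MQR21]. We also use the shape bound [DOV22, Corollary 10.7]:
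$$\Big|\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\mathfrak C\,(t-s)^{1/3}\log^{4/3}\!\Big(\frac{2(\|\mathbf u\|+2)^{3/2}}{t-s}\Big)\log^{2/3}(\|\mathbf u\|+2),\tag{6.2}$$
where $\mathbf u=(x,s;y,t)$ and $\mathbb E\exp(c\,\mathfrak C^{3/2})<\infty$ for some $c>0$.

These give (a), (b), (c), (R1) and (R2) for $\Phi^{\mathcal L}$. The mean of $\Phi^{\mathcal L}_{0,\delta}W(0)$ is both additive in $\delta$ and proportional to $\delta^{1/3}$, so it vanishes. Shear invariance and (6.2) then give (R4).

Property (R3) follows from the convergence of exponential last passage percolation and its geodesics to $\mathcal L$ [DV21]. Indeed, passage times restricted to disjoint strips are independent. By (6.2), the relevant geodesics move by less than $r/4$ in time $\delta$, outside an event of negligible probability. See also the appendix of [Dau22] for this argument.

Thus $\Phi^{\mathcal L}$ has all the properties in Proposition 6.2. By time reversal, the pairs $(W,W^\dagger)$ with
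$$W^\dagger(x)=\inf_y\{W(y)-\mathcal L(x,0;y,\delta)\}$$
are regular of sign $-$.

## 7 Identification of the limit

We continue with the notation of Section 6 and set
$$d=\delta^{2/3-2\kappa},\qquad e=\delta^{1/3-2\kappa},\qquad L=\delta^{-\kappa}.$$

### 7.1 Passing between the two members of a pair

**Lemma 7.1.** *There are probability measures $\nu_+$ and $\nu_-$, depending only on $\delta$, with the following property. For any regular pair of sign $\pm$ and any $z_1\le z_2$ in $[-2L,2L]$, the law of*
$$\big(W'(z_1)-W(z_1-d),\ \ dW'|_{[z_1,z_2]},\ \ W(z_2+d)-W'(z_2)\big)$$
*is within negligible total variation of $\nu_\pm\otimes\mathrm{Wiener}\otimes\nu_\mp$.*

*Proof.* Fix $n$ and let $N=2n+3$. Put
$$g_1=W'(z_1)-W(z_1-Nr),\qquad g_2=W(z_2+Nr)-W'(z_2).$$
We first show that, for $i,j\le n$ and any function $|\phi|\le1$ of $dW'|_{[z_1,z_2]}$,
$$\mathbb E[g_1^ig_2^j\phi]=\mathbb Eg_1^i\;\mathbb Eg_2^j\;\mathbb E\phi+\text{negligible}.\tag{7.1}$$

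Write $g_1$ as $W'(z_1-(N-1)r)-W(z_1-Nr)$ plus the increments of $W'$ over $2n+2$ consecutive blocks of length $r$. Each monomial in the expansion of $g_1^i$ leaves two adjacent blocks unused. The same holds for $g_2^j$.

Cut at the middle of these two gaps. By (R3), the expectation factorises into three parts, up to a negligible error. The middle part involves only increments of $W'$ over disjoint intervals, so it factorises exactly by (R1). Summing over monomials gives (7.1).

Next we compute cumulants. Take $z_1=z_2=0$, so that $I=g_1+g_2$ is the increment of $W$ over $[-Nr,Nr]$. By (7.1), mixed cumulants of $g_1$ and $g_2$ of order at most $n$ are negligible. Hence, for $j<n$, the cumulant of $g_1$ of order $j+1$ equals, up to a negligible error,
$$\operatorname{cum}(g_1,\underbrace{I,\dots,I}_{j})=2^j\,\partial_\theta^j\,\mathbb E[g_1\mathcal E_\theta]\big|_{\theta=0}.$$

By (R4), $\mathbb E[g_1\mathcal E_\theta]$ equals $Nr\theta\pm\delta\theta^2/4$ up to a negligible error. All its derivatives are bounded on $[-1,1]$, so by interpolation the error remains negligible after differentiation. The cumulants of $g_1$ are therefore $0,\ 2Nr,\ \pm2\delta,\ 0,\dots$, up to negligible errors. Since $I$ is Gaussian, those of $g_2$ are $0,\ 2Nr,\ \mp2\delta,\ 0,\dots$.

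By (R3), the first and third variables in the lemma are obtained from $g_1$ and $g_2$ by adding independent Gaussians of variance $2(d-Nr)$, up to a negligible error. Expand their densities to order $n$ in $g_1$ and $g_2$. The remainder in total variation is $O((r/d)^{n/2})=O(\delta^{\kappa n/2})$.

By (7.1), the main term is a product. Its two outer factors depend only on the cumulants just computed. Since $n$ is arbitrary, we may take $\nu_\pm$ to be the law of the first variable for one fixed regular pair of sign $\pm$. $\square$

Let $a$ be continuous and $b$ lower semicontinuous on $[-L,L]$. Say that $(a,b)$ is *pinched* if $b(x')-a(x)\le4e$ for some $x,x'\in[-L,L]$ with $|x-x'|\le3d$.

Let $(W,W')$ be regular of sign $+$, and let $(W,W^\dagger)$ be regular of sign $-$. We compare the two choices
$$(U,V)=(W,W')\qquad\text{and}\qquad(U,V)=(W^\dagger,W).\tag{7.2}$$

**Lemma 7.2.** *Let $z_0=-L-3d$, and for $y\in\mathbb R$ put $m=y-U(z_0)$. If $(a,b)$ is not pinched, then*
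$$\mathbb P\big(U+m\ge a\ \text{ and }\ V+m\le b\ \text{ on }[-L,L]\big)$$
*differs negligibly between the two choices in (7.2). This holds uniformly in $a$, $b$ and $y$.*

*Proof.* Absorb $m$ into $U$ and $V$. Set $a=-\infty$ and $b=+\infty$ outside $[-L,L]$. Let $z_j=z_0+jd$, and let $\bar a_j$ and $\underline b_j$ be the supremum of $a$ and the infimum of $b$ on $[z_j,z_{j+2}]$.

We explore from left to right, observing only one process at a time and starting with $U$.

- Suppose we are observing $U$ at $z_j$. If $U(z_j)\le\underline b_j-e$, reveal $U$ on $[z_j,z_{j+1}]$ and check that $U\ge a$ there. Otherwise *switch*: reveal only $V(z_{j+1})$, check nothing, and continue with $V$.
- Suppose we are observing $V$ at $z_j$. If $V(z_j)\ge\bar a_j+e$, reveal $V$ on $[z_j,z_{j+1}]$ and check that $V\le b$ there. Otherwise switch to $U$ in the same way.

By (R1) and (R2), outside an event of negligible probability, any two values of $U$ or $V$ at points of $[-2L,2L]$ within distance $3d$ differ by at most $e/2$. We claim that the exploration then decides the event in the lemma correctly.

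A step that follows $U$ from $z_j$ guarantees $V\le b$ on $[z_j,z_{j+2}]$, and symmetrically for $V$. So only the switching cells need attention. Consider a switch from $U$ at $z_j$. As there is no pinch, $U(z_j)>\bar a_j+3e$, so $U\ge a$ on this cell. Two consecutive switches would also produce a pinch. The preceding step therefore followed $U$, which guarantees $V\le b$ on the present cell. Switches from $V$ are symmetric, and the claim follows.

It remains to compare the laws of the two explorations. Suppose the process being observed at $z_j$ is $W$. Then everything revealed so far depends only on the data that (R3) attaches to the interval left of $z_j$. The next step along $W$, or the next complete excursion along the other process, depends on the data to the right. Lemma 7.1 gives the law of such an excursion, for each possible endpoint.

Sum the errors over the polynomially many starting points and endpoints. Each exploration is then within negligible total variation of a Markov chain. In that chain, revealed pieces are Brownian, switches from $U$ to $V$ have increment law $\nu_+$, and switches from $V$ to $U$ have increment law $\nu_-$. The chain is the same for both choices in (7.2). $\square$

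### 7.2 Pinches are rare

Let $\varphi\in\mathcal P$ equal a constant minus $|x|$ near each of $\pm\infty$. Let $W_0$ be a Brownian motion independent of $\mathcal L$, and put
$$a_0=W_0+\varphi,\qquad a_s=\Phi^{\mathcal L}_{0,s}a_0.$$

**Lemma 7.3.** *Let $W$, $a_s$ and a random lower semicontinuous function $b$ be independent, with $W$ Brownian. Consider the set of $(m,c)\in\mathbb R^2$ such that $(a_s,b+c)$ is pinched and*
$$a_s-e\le W+m\le b+c+e\qquad\text{on }[-2L,2L].$$
*The expected Lebesgue measure of its intersection with $[-\delta^{-2},\delta^{-2}]\times[0,1]$ is $o(\delta)$. This holds uniformly in $b$ and in bounded $s$.*

*Proof.* *Step 1: $a_s$ is locally close to Brownian.* Let $I$ be a unit interval. Make $\varphi$ constant on each side beyond distance $D=(\log1/\delta)^{3/4}$ from $I$. By (6.2) and translation invariance, this changes $a_s|_I$ with negligible probability.

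The increments of the modified initial condition have a density with respect to Brownian motion. Its $L^p$ norm is $e^{O(D)}=\delta^{-o(1)}$ for every $p$. By Brownian invariance and Hölder's inequality, we may therefore treat $a_s|_I$ as Brownian. In polynomially small probabilities this costs at most a factor $\delta^{-\kappa}$.

In particular, outside an event of negligible probability, $a_s$ and $W$ oscillate by at most $e$ on each interval of length $3d$ in $[-2L,2L]$.

*Step 2: reduction to near-minimisers.* Put $X=W-a_s$ and $X'=b-W$. For $(m,c)$ in the set, we have $m+X\ge-e$ and $c-m+X'\ge-e$. At the pinch, $X(x)+X'(x')+c\le5e$.

Thus $m+\inf X$ and $c-m+\inf X'$ both lie in $[-e,6e]$, so the set has measure $O(e^2)$. Moreover, if it is not empty, then $x'$ is within $23e$ of minimising both $X$ and
$$X''=X+2X'=2b-(W+a_s).$$
Cover $[-L,L]$ by the middle halves of $O(L)$ unit intervals $I$. When $a_s|_I$ is Brownian, the increments of $X$ and $X''$ on $I$ are independent.

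*Step 3: near-minimisers of $X''$ are few.* Condition on $b$. Take an interval of length $\lambda\in\{1,e\}$ and divide it into $n\asymp\sqrt\lambda/e$ cells of length $e\sqrt\lambda$. Let $\mathcal N$ be the number of even-numbered cells that contain a point within $23e$ of minimising $X''$ on this interval.

Fix $k$ such cells, and condition on the Brownian increments inside them. The increments across the gaps are independent Gaussians. So the probability that the $k$ cell minima are within $23e$ of each other is at most a constant times $\prod_i e\,(j_ie\sqrt\lambda)^{-1/2}$, where $j_i$ are the lengths of the gaps in cells. Each factor has a bounded sum over $j_i\le n$. Hence $\mathbb E\mathcal N^k\lesssim n$ for every $k$. The same holds for odd-numbered cells.

Apply this first to $I$, and then to each of its cells of length $e$. Outside an event of negligible probability, the near-minimisers of $X''$ on $I$ are covered by $\delta^{-\kappa}$ intervals of length $e^{3/2}$.

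*Step 4: conclusion.* Consider a given interval of length $e^{3/2}$ meeting the middle half of $I$. By the reflection principle on each side, it contains a near-minimiser of $X$ with probability $O(e^{3/2})$. Combining all the factors, the expected measure is
$$O\big(e^2\cdot e^{3/2}\cdot\delta^{-3\kappa}\big)=O(\delta^{7/6-10\kappa})=o(\delta).\qquad\square$$

### 7.3 Exchanging time slabs

**Proposition 7.4.** *Let $\Phi^\infty$ have properties (a)–(d) of Proposition 6.2. Then $\Phi^\infty_{0,t}f$ and $\Phi^{\mathcal L}_{0,t}f$ have the same law, for every positive $t\in\mathbb T$ and every $f\in\mathcal C$.*

*Proof.* Take $\Phi^\infty$, $\mathcal L$, $W_0$ and $W$ independent, and let $a_s$ be as above. Fix $\mathfrak b\in\mathcal P$ equal to a constant plus $|x|$ near each of $\pm\infty$. Put $b_t=\mathfrak b$, and for $s<t$ define
$$b_s=\sup\{f\in\mathcal P:\ \Phi^\infty_{s,t}f\le\mathfrak b\}.$$
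By property (c), $b_s\ge|x|/2-C_s$, where $C_s$ has uniformly bounded moments. For $g\in\mathcal C$ we have
$$\Phi^\infty_{s,t}g\le\mathfrak b\iff g\le b_s.\tag{7.3}$$
Indeed, the family defining $b_s$ is closed under finite maxima and under passing to smaller functions. By compactness, any $g\le b_s$ is a limit in $\mathcal C$ of members of this family. Continuity then gives one implication, and the other follows by approximating $g$ from below.

For a bounded measurable function $\Psi\ge0$, set
$$\mathcal Z(s)=\mathbb E\Big[\Psi(W_0)\int_0^1\!dc\int_{\mathbb R}dm\ \mathbf 1\{a_s\le W+m\le b_s+c\}\Big].$$
Let $\delta=t/n$, and let $s<t$ be a multiple of $\delta$. By (7.3) and the composition rule, the indicator in $\mathcal Z(s)$ is that of
$$a_s\le W+m,\qquad\Phi^\infty_{s,s+\delta}W+m\le b_{s+\delta}+c.$$
By the variational formula for $\mathcal L$, the indicator in $\mathcal Z(s+\delta)$ is that of
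$$a_s\le W^\dagger+m,\qquad W+m\le b_{s+\delta}+c,$$
where $W^\dagger$ is defined using the slab $[s,s+\delta]$. These are the two choices in (7.2), and in both the pair $(U,V)$ is independent of $(W_0,a_s,b_{s+\delta})$.

We next localise. By (6.2), $\sup_x(a_s(x)+|x|/2)$ and $|a_s(0)|$ have uniformly bounded moments. By (7.3), any admissible $m$ satisfies
$$a_s(0)-U(0)\le m\le\mathfrak b(0)+1-\Phi^\infty_{s+\delta,t}V(0),$$
and both ends have bounded moments. Outside an event of negligible probability, the infima of $U-a_s$ and $b_{s+\delta}-V$ over $\mathbb R$ therefore equal their infima over $[-L,L]$. So, at negligible cost, we may impose the constraints only on $[-L,L]$ and restrict to $|m+U(z_0)|\le1/\delta$.

If $(a_s,b_{s+\delta}+c)$ is not pinched, Lemma 7.2 shows that the two contributions differ negligibly. If it is pinched, we use the constraints on $[-2L,2L]$ instead. There $|U-W|$ and $|V-W|$ are at most $e$ outside an event of negligible probability, so Lemma 7.3 bounds each contribution by $o(\delta)$. Thus $\mathcal Z(s+\delta)-\mathcal Z(s)=o(\delta)$ uniformly in $s$, and
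$$\mathcal Z(0)=\mathcal Z(t).$$

The quantity $\mathcal Z(t)$ does not involve $\Phi^\infty$. The same identity holds when $\Phi^\infty$ is replaced by an independent copy of $\Phi^{\mathcal L}$. Let $\mu$ be the law of $W+m$ under $\mathbb P\otimes dm$, and define
$$\mathfrak f(g)=\int_0^1\Big(\mathbb P(\Phi^\infty_{0,t}g\le\mathfrak b+c)-\mathbb P(\Phi^{\mathcal L}_{0,t}g\le\mathfrak b+c)\Big)dc.$$
Since $\Psi$ is arbitrary, for almost every $W_0$ and all admissible $\varphi$,
$$\int\mathbf 1\{g\ge W_0+\varphi\}\,\mathfrak f(g)\,\mu(dg)=0.$$

Let $W_0+\varphi$ converge to prescribed values at finitely many rational points, including $0$, and to $-\infty$ elsewhere. The measure $|\mathfrak f|\mu$ is finite on each set $\{g(0)\ge\alpha\}$, so dominated convergence applies. It shows that $\mathfrak f\mu$ vanishes on all finite-dimensional upper orthants. Hence $\mathfrak f=0$ $\mu$-almost everywhere.

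Now let $\mathfrak b$ increase to $+\infty$ away from finitely many rational points. For $\mu$-almost every $g$, the finite-dimensional laws of $\Phi^\infty_{0,t}g$ and $\Phi^{\mathcal L}_{0,t}g$ then agree after subtracting an independent uniform constant. The characteristic function of the uniform law is non-zero on a dense set, so the laws themselves agree.

Finally, every $f\in\mathcal C$ is a limit in $\mathcal C$ of such functions $g$, by the support theorem for Brownian motion. Both maps are continuous, which completes the proof. $\square$

## 8 Main convergence results

Let $\mathrm{NW}$ be the set of functions that take rational values on a non-empty finite set of rationals and equal $-\infty$ elsewhere. We use the following result of Dauvergne and Zhang [DZ24, Theorem 1.2 and the remark after it].

> Let $\mathcal K_{s,t}$ be random maps from $\mathrm{NW}$ to upper semicontinuous functions, indexed by a countable dense set of times. Suppose that each $\mathcal K_{s,t}f$ has the law of $\Phi^{\mathcal L}_{s,t}f$, that the maps are independent over disjoint intervals, and that they commute with rational constants. Suppose also that $g\le\mathcal K_{s,s'}f$ implies $\mathcal K_{s',t}g\le\mathcal K_{s,t}f$, for $f,g\in\mathrm{NW}$. Then there is a directed landscape $\mathcal L$ such that almost surely $\mathcal K_{s,t}f=\Phi^{\mathcal L}_{s,t}f$ for all $s<t$ and $f\in\mathrm{NW}$.

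*Proof of Theorem 1.2.* Let $\Phi^\infty$ be any limit given by Proposition 6.2. For $f\in\mathrm{NW}$, put
$$f_A(x)=\max_z\{f(z)-A|x-z|\},\qquad\mathcal K_{s,t}f=\inf_A\Phi^\infty_{s,t}f_A.$$
Proposition 7.4 and monotone convergence give the required marginal laws. Independence and commutation with constants are inherited from $\Phi^\infty$.

Suppose $g\le\mathcal K_{s,s'}f$. For any $A$ and any $\alpha>0$, we have $g_{A'}-\alpha\le\Phi^\infty_{s,s'}f_A$ once $A'$ is large. The composition rule then gives $\mathcal K_{s',t}g\le\mathcal K_{s,t}f$. So $\mathcal K$ is driven by a directed landscape $\mathcal L$.

For $f\in\mathcal C$, take the supremum over elements of $\mathrm{NW}$ lying below $f$. This gives $\Phi^\infty_{s,t}f\ge\Phi^{\mathcal L}_{s,t}f$. The two sides have the same law by Proposition 7.4, so they are almost surely equal. All subsequential limits therefore coincide in law. $\square$

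*Proof of Corollary 1.3.* Proposition 5.3 gives $\tau_\varepsilon(\varepsilon^{-20})\lesssim\varepsilon^{-45}$. So $t\ge\varepsilon^{-50}$ implies $\ell_\varepsilon(t)\ge\varepsilon^{-20}$. The variable $\Phi^{\mathcal L}_{0,1}0\,(0)$ has the continuous distribution function $F_1(2^{2/3}\,\cdot)$ [MQR21]. If the first assertion failed, there would be a sequence $(\varepsilon_n,t_n)$ contradicting Theorem 1.2.

The rescaled heights are bounded in every $L^p$, by Lemma 5.1 and Proposition 5.2. Hence $\operatorname{Var}h(t,0)\asymp\ell_\varepsilon(t)$ in the same range. By Proposition 5.3, $\tau_\varepsilon(2\ell)/\tau_\varepsilon(\ell)\to2^{3/2}$ as $\varepsilon\to0$, uniformly in $\ell\ge\varepsilon^{-20}$. Iterating this gives the variance bounds. $\square$

## Appendix A. Two bounds on the fundamental solution

Let $b$ be continuous with $|b|\le1$, and let $p$ solve $\partial_rp=\partial_z^2p+b\,\partial_zp$ with $p(0)=\delta_0$. We use three classical facts.

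- On bounded time intervals, $p$ satisfies two-sided Gaussian bounds [Aro68].
- Positive solutions of the adjoint equation satisfy the parabolic Harnack inequality [AS67].
- The number of sign changes of a solution does not increase in time [Ang88]. Applied to $p$ minus a constant, this shows that $p(r,\cdot)$ is unimodal.

**Lemma A.1.** *Let $m>0$ solve the adjoint equation $-\partial_rm=\partial_z^2m-\partial_z(bm)$ on $[0,t)$. Assume that $m$ is bounded at each time, or is integrable with a Gaussian tail.*

(i) *If $t>s_0+1$, then*
$$\int_0^{s_0}\!\!\int m\,|\partial_zp|\,e^{-|z|}\,dz\,dr\le C(s_0)\,m(0,0).$$

(ii) *If $V$ solves the same equation as $p$ on $[1,t)$ and $|V(1,z)|\le e^{-cz^2}$, then*
$$\int_1^t\!\!\int m\,|\partial_zp|\,|\partial_zV|\,dz\,dr\le C(c)\,m(0,0).$$

*The constants do not depend on $t$, $b$ or $m$.*

*Proof.* By duality, $\int m(r)p(r)\,dz=m(0,0)$ for all $r$.

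(i) The Gaussian bounds place the mode of $p(r,\cdot)$ in $|z|\le A\sqrt r$, for some $A=A(s_0)$. With $\phi=e^{-|z|}$, unimodality gives
$$|\partial_zp|\,\phi\le\phi'\,\partial_zp+2|\partial_zp|\,\mathbf 1_{|z|\le A\sqrt r}.$$
Harnack's inequality gives $m(r,z)\lesssim m(0,0)$ for $|z|\le A\sqrt r$. Also $\int|\partial_zp|\,dz=2\sup p\lesssim r^{-1/2}$. So the second term contributes $O(m(0,0))$.

For the first term, note that
$$\frac d{dr}\int mp\phi=-\int m\big(2\phi'\partial_zp+p\phi''+bp\phi'\big).$$
Here $\phi''=\phi-2\delta_0$ and $\phi+b\phi'\ge0$. Therefore
$$2\int_0^{s_0}\!\!\int m\,\phi'\,\partial_zp\le m(0,0)+2\int_0^{s_0}m(r,0)p(r,0)\,dr\lesssim m(0,0).$$

(ii) The Gaussian lower bound gives $|V|^{1/\gamma}\lesssim p$ at time $1$, for some $\gamma\in(0,1)$. Since $|V|^{1/\gamma}$ is a subsolution, this persists at later times. Put
$$\Theta=Ap^{1+\gamma}+p^{1-\gamma}V^2.$$
Using $V^2\lesssim p^{2\gamma}$, a direct computation shows that, for $A$ large,
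$$-(\partial_r-\partial_z^2-b\,\partial_z)\Theta\ \ge\ p^{\gamma-1}(\partial_zp)^2+p^{1-\gamma}(\partial_zV)^2\ \ge\ 2|\partial_zp|\,|\partial_zV|.$$
Integrate against $m$. The result is at most $\int m(1)\Theta(1)\lesssim\int m(1)p(1)=m(0,0)$, because $p(1,\cdot)$ is bounded. $\square$
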